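\documentclass[11pt,a4paper]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\WW}{{\mathbb W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\inv}{\mathrm{inv}}
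\newcommand{\Kt}{K^{\mathrm{top}}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Kos}{Kos}
\def\quot{/\!\!/}

\begin{document}

\title[On the decomposition theorem for noncommutative resolutions]{On the decomposition theorem for noncommutative resolutions and the K-theory of symmetric stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a decomposition theorem for every coherent sheaf of algebras $\Lambda$ of finite global dimension on a quasi-projective complex variety $X$. The rational topological K-theory and the periodic cyclic homology of $\Lambda$ are direct sums of intersection cohomology groups of subvarieties of $X$, with coefficients determined by the Euler form of $\Lambda$. In particular, the intersection cohomology of $X$ occurs in every noncommutative resolution. We deduce a K-theoretical integrality theorem for smooth GIT quotient stacks. In the symmetric case we find the coefficients in closed form. This computes the complexified topological K-theory of quasi-BPS categories for every reductive group, weight and potential.
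\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a quasi-projective complex variety and let $\Lambda$ be a coherent sheaf of $\cO_X$-algebras which has finite global dimension on affine open sets. The main examples are the noncommutative resolutions of $X$. For an irreducible closed subvariety $Z\subset X$ let $A$ be the strict henselization of $X$ at the generic point of $Z$, and put
\[
L_Z:=\im\bigl(K_0(\text{finite length $\Lambda_A$-modules})_\QQ\to K_0(\Lambda_A)_\QQ\bigr).
\]
This is the span of the simple $\Lambda_A$-modules modulo the kernel of the Euler form. The Galois group of $\CC(Z)$ acts on it, so it is a local system on a dense open subset of $Z$.

We normalize the intersection complex $\IC(Z,L)$ to be generically $L$ in degree $0$. For $\epsilon\in\ZZ/2\ZZ$ we write $\IH^\epsilon(Z,L)$ for the sum of its hypercohomology groups of parity $\epsilon$. Our first result is the noncommutative counterpart of the decomposition theorem of \cite{BBDG}.

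\begin{theorem}\label{thm A}(Theorem \ref{decomposition})
We have $L_Z=0$ for all but finitely many $Z$, and
\[
\Kt_\epsilon(\Lambda)_\QQ\simeq\bigoplus_Z\IH^\epsilon(Z,L_Z),\qquad
HP_\epsilon(\Lambda)\simeq\bigoplus_Z\IH^\epsilon(Z,L_Z)_\CC .
\]
These isomorphisms come from an isomorphism of complexes of sheaves on $X$.
\end{theorem}

\begin{corollary}(Corollary \ref{IH summand})
Assume that $X$ is irreducible and that $\Lambda$ has support $X$. Then $\IH^\epsilon(X,\CC)$ is a direct summand of $HP_\epsilon(\Lambda)$. Moreover, the local intersection cohomology of $X$ at a point $x$ vanishes in odd degrees, and its total dimension is at most the number of simple $\Lambda$-modules supported at $x$.
\end{corollary}

\begin{remark}
P\u{a}durariu \cite[\S1.2]{Pa} predicted such a summand for natural noncommutative resolutions of good moduli spaces. He found it for window categories of symmetric stacks whose Kirwan resolution is a scheme. That work, like \cite{SV3}, uses an embedding into a geometric resolution. No such embedding is known for a general $\Lambda$. We show that one always exists at the level of rational noncommutative motives over $X$ (Theorem \ref{geometric}). For Azumaya algebras, orbifolds and finite dimensional algebras see \cite{TV1,TV2,Or}.
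\end{remark}

Our motivation comes from Hall algebras. For a symmetric quiver, Lunts, \v{S}penko and Van den Bergh \cite{LSV} embed the K-theoretical Hall algebra in a twist of the completed cohomological Hall algebra. Such a comparison sees only the formal neighbourhood of the identity in the gauge group. The cohomological side is built from the intersection cohomology of moduli spaces \cite{Ef,MR,DM}, and this ``integrality theorem'' has been extended to arbitrary reductive groups \cite{He,BDIKP,HK}, using \cite{Ki}. Theorem \ref{thm A} gives the K-theoretical version without completion.

Let a reductive group $G$ act on a smooth variety $M$ with quasi-projective good quotient $X=M\quot G$, and put $\cX=[M/G]$. A point $x$ of a Luna stratum $S\subset X$ has a stabilizer $G_x$ and a normal representation $N_x$. Let $J_x\subset\Rep(G_x)_\CC$ be the image of the equivariant K-theory of the null cone of $N_x$. These spaces form a local system $\cJ_S$ on $S$.

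\begin{theorem}(Theorem \ref{integrality})
We have $\Kt_\epsilon(\cX)_\CC\simeq\bigoplus_S\IH^\epsilon(\bar S,\cJ_S)$.
\end{theorem}

Suppose now that $\cX$ is symmetric, i.e.\ every $N_x$ is self-dual. A weight $\delta\in\operatorname{Pic}(\cX)_\QQ$ defines a window category $\WW_\delta\subset\Perf(\cX)$, which globalizes the noncommutative resolutions of \cite{SV1}. For a function $f$ on $X$ the category of matrix factorizations $\MF(\WW_\delta,f)$ is called a \emph{quasi-BPS category}. Consider the multivalued function
\begin{equation}\label{theta}
\Theta_\delta(h)=h^\delta\left(\frac{\det(1-h\mid N_x)}{\det(1-h\mid\mathfrak g_x/\mathfrak g_x^h)}\right)^{1/2}
\end{equation}
of a general element $h\in G_x$. Let $\cL_{S,\delta}$ be the local system of those regular class functions on $G_x$ which on each connected component are a constant multiple of a branch of $\Theta_\delta$. Its rank is at most the number of conjugacy classes of $\pi_0(G_x)$.

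\begin{theorem}\label{thm C}(Theorem \ref{window theorem}, Corollary \ref{quasi-BPS})
Let $\cX$ be symmetric. For every $\delta$ and $f$ we have
\begin{align*}
\Kt_\epsilon(\WW_\delta)_\CC\simeq HP_\epsilon(\WW_\delta)&\simeq\bigoplus_S\IH^\epsilon(\bar S,\cL_{S,\delta}),\\
\Kt_\epsilon(\MF(\WW_\delta,f))_\CC&\simeq\bigoplus_S\bigoplus_{k\equiv\epsilon}H^k\bigl(f^{-1}(0),\varphi_f^{\inv}\IC(\bar S,\cL_{S,\delta})\bigr),
\end{align*}
where $\varphi_f^{\inv}$ denotes the monodromy invariant vanishing cycles.
\end{theorem}

The terms on the right are pieces of the BPS cohomology of the fixed point stacks $[M^t/Z_G(t)]$, $t\in G$ (Proposition \ref{sectors}). Even for connected $G$ some of them do not come from cocharacters, in contrast with the cohomological theory (\S\ref{matrices}).

\begin{remark}
For symmetric quivers Theorem \ref{thm C} is due to P\u{a}durariu and Toda \cite{PT}. From them we take the idea of combining relative topological K-theory with \cite{BBDG}. For general stacks, the comparison of quasi-BPS categories with BPS cohomology is left as an open question by Bu, P\u{a}durariu and Toda \cite[\S1.2.7]{BPT}. Theorem \ref{thm C} answers it for smooth symmetric GIT quotient stacks with a potential. We do not treat the quasi-smooth or the merely quasi-symmetric windows of \cite{BPT}. Our isomorphisms are additive and, as in \cite{BBDG}, they are not canonical.
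\end{remark}

\section{Review of relative topological K-theory}\label{sect K}

Apart from spectra of local rings, all schemes are quasi-projective over $\CC$. An \emph{$X$-linear category} is a small idempotent complete stable $\infty$-category with an action of $\Perf(X)$. Functors are exact and $X$-linear. For $T\to X$ we put $\cC_T=\cC\otimes_{\Perf(X)}\Perf(T)$. For a closed subset $Z\subset X$ we let $\cC^Z$ be the kernel of $\cC\to\cC_{X\setminus Z}$.

For a bounded constructible complex $F$ on $X(\CC)$ we put
\[
F^{\per}:=F\otimes\QQ[\beta^{\pm1}]=\bigoplus_{n\in\ZZ}F[2n].
\]
This sum is also a product, so $(-)^{\per}$ commutes with direct images and with $i^*$ and $i^!$.

\subsection{The sheaf $\cK(\cC)$}
The presheaf of homotopy K-theory spectra $T\mapsto KH(\cC_T)$ on smooth $X$-schemes defines a module over the motivic K-theory spectrum of $X$. We denote its rational Betti realization by $\cK(\cC)$. It is a sheaf of $\QQ[\beta^{\pm1}]$-modules on $X(\CC)$; see \cite[\S3]{BRTV} and \cite{Mo}. We use the following properties.
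\begin{enumerate}
\item[(K1)] $\cK$ is lax monoidal, commutes with filtered colimits, and takes exact sequences of categories to triangles. In particular it is \emph{additive}: the map $\cK(a)$ depends additively on the class $[a]\in K_0(\Fun_X(\cC,\cD))$.
\item[(K2)] $\cK$ commutes with smooth base change. A functor which induces an equivalence on $KH$ after every base change to a smooth affine $X$-scheme induces an isomorphism on $\cK$. For $U\to X$ \'etale there is a natural Chern character $K_0(\cC_U)\to H^0(U,\cK(\cC))$.
\item[(K3)] For $\pi:Y\to X$ we have $\cK(\Perf Y)=(R\pi_*\QQ)^{\per}$, compatibly with pull-backs and Chern characters.
\item[(K4)] Over a point $\cK$ is the rationalization of Blanc's $\Kt$ \cite{Bl,AH}. In general there is a natural map $\Kt(\cC)_\QQ\to R\Gamma(X,\cK(\cC))$, which is an isomorphism for $\cC=\Perf(Y)$.
\item[(K5)] $KH(B)=KH(H^0(B)/I)$ for a connective dg algebra $B$ and a nilpotent ideal $I\subset H^0(B)$ \cite{LT}.
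\end{enumerate}
Properties (K3) and (K4) rest on the compatibility of the Betti realization with direct images \cite{Ay}. By (K5) they hold also for derived schemes $Y$.

\subsection{Dominated categories}

\begin{definition}
The category $\cC$ is \emph{dominated} by $\cD$ if there are functors $a:\cC\to\cD$, $b:\cD\to\cC$ and an integer $m\geq1$ such that $[ba]=m[\mathrm{id}]$ in $K_0(\Fun_X(\cC,\cC))$.
\end{definition}

This relation is transitive. It makes every $\QQ$-linear additive invariant of $\cC$ a retract of that of $\cD$, naturally in the invariant. Hence a natural transformation of such invariants which is invertible on $\cD$ is invertible on $\cC$.

\begin{lemma}\label{base change}
Let $\cC$ be dominated by $\Perf(Y)$, where $Y$ is a smooth scheme with a projective map to $X$. Let $i:Z\to X$ be a closed embedding. Then the natural maps
\begin{align*}
\cK(\cC^Z)&\to i_*i^!\cK(\cC), & i_*i^*\cK(\cC)&\to\cK(\cC_Z),\\
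\Kt(\cC)_\QQ&\to R\Gamma(X,\cK(\cC)), & \Kt(\cC)_\CC&\to HP(\cC)
\end{align*}
are isomorphisms.
\end{lemma}

\begin{proof}
The first two maps exist because $\cK(\cC^Z)$ and $\cK(\cC_Z)$ vanish outside $Z$, by (K2). We may assume that $\cC=\Perf(Y)$. The first map is then invertible by (K1) and (K3), and the second by (K3), (K5) and proper base change. The third is invertible by (K4) and the fourth by \cite{Bl}.
\end{proof}

\section{Review of GIT quotient stacks following \cite{SV2}}\label{sect GIT}

Let $G$, $M$, $X$ and $\cX$ be as in the introduction, and let $p:\cX\to X$ be the quotient map. The group $G$ need not be connected. By \cite{HLP}, $\Kt(\cX):=\Kt(\Perf\cX)$ is the equivariant topological K-theory of $M$ for a maximal compact subgroup of $G$.

\begin{theorem}\label{SOD}\cite[Theorem 1.1.2]{SV2}
There is an $X$-linear semi-orthogonal decomposition $\Perf(\cX)=\langle\dots,\cD_{-1},\cD_0\rangle$ with $\cD_{-i}\simeq\Perf(\Lambda_i)$, where each $\Lambda_i$ is a coherent sheaf of $\cO_X$-algebras of finite global dimension.
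\end{theorem}

\subsection{Local structure}\label{local structure}
For a closed point $x\in X$ choose a point of $M$ in the closed orbit over $x$, and let $G_x$ be its stabilizer. Write the normal space to the orbit as $\CC^s\oplus N_x$, where $G_x$ acts trivially on $\CC^s$ and $N_x^{G_x}=0$. By Luna's slice theorem \cite{Lu1}, $x$ has an affine \'etale neighbourhood $U$ with an \'etale map $U\to\CC^s\times N_x\quot G_x$ such that $\cX_U$ is the pull-back of $\CC^s\times[N_x/G_x]$. We call $U$ a \emph{chart}.

The \emph{strata} of $X$ are the connected components of the loci on which the conjugacy class of $G_x$ is constant. They are smooth and finite in number. In a small chart the stratum $S$ through $x$ is the preimage of $\CC^s\times\{0\}$.

We identify $\Rep(G_x)_\CC$ with the ring of regular class functions on $G_x$. For $x\in S$ these rings form a local system $\cR_S$, which is trivialized by the charts. For $U\to X$ \'etale and $F\in\Perf(\cX_U)$, the section $u\mapsto[F|_u]$ of $\cR_S$ is flat.

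Let $A$ be the strict henselization of a chart at a point, not necessarily closed, over $S$. Vector bundles on $\cX_A$ are projective objects. So by Nakayama's lemma every perfect complex on $\cX_A$ is isomorphic to a complex with terms $\rho_k\otimes\cO$, where $\rho_k$ is the $k$-th cohomology of its fibre at the closed point. In particular
\begin{equation}\label{local K0}
K_0(\cX_A)=\Rep(G_x).
\end{equation}

\subsection{Case of a symmetric stack}\label{windows}
Assume that $N_x\simeq N_x^*$ for all $x$. This holds, for example, if $M$ is an invariant open subset of a self-dual representation. Fix $\delta\in\operatorname{Pic}(\cX)_\QQ$.

If a cocharacter $\mu$ of $G$ fixes a point $y\in M$, let $n(\mu)$ be the sum of its positive weights on $T_yM$ minus the sum of its positive weights on $\mathfrak g$. Let $\langle\mu,\delta\rangle$ be its weight on $\delta|_y$. The \emph{window category} $\WW_\delta=\WW_\delta(\cX)$ consists of the perfect complexes $F$ such that, for all such $(y,\mu)$, the weights of $\mu$ on $H^*(F|_y)$ lie in
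\begin{equation}\label{window}
\langle\mu,\delta\rangle+\left[-\tfrac12n(\mu),\tfrac12n(\mu)\right].
\end{equation}
For a cocharacter of $G_x$ the number $n(\mu)$ can equally be computed from $N_x$ and $\mathfrak g_x$.

An irreducible representation $\rho$ of $G_x$ is \emph{admissible} if its weights lie in \eqref{window} for all cocharacters $\mu$ of $G_x$. As $n(-\mu)=n(\mu)$, it suffices to check the upper bounds. In a small chart $\delta$ is pulled back from $BG_x$, and then $\rho\otimes\cO$ lies in the window category if and only if $\rho$ is admissible. Let $W_x\subset\Rep(G_x)_\CC$ be the span of the admissible representations. It is finite dimensional.

\begin{theorem}\label{window SOD}\cite[\S1.2.2]{BPT}
The inclusion $\WW_\delta\subset\Perf(\cX)$ has a right adjoint. For $U\to X$ \'etale we have $(\WW_\delta)_U=\WW_\delta(\cX_U)$.
\end{theorem}

Indeed, $\WW_\delta$ is the rightmost term of the semi-orthogonal decomposition in loc.\ cit., whose other terms are Hall inductions of window categories. Earlier versions are in \cite{SV2} and \cite[\S3]{Pa}. The base change of this decomposition to $U$ is contained term by term in the decomposition for $\cX_U$, so the two coincide.

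\begin{lemma}\label{window dominated}
For large $r$ the category $\WW_\delta$ is dominated by $\Perf(\Lambda_0\times\dots\times\Lambda_r)$.
\end{lemma}

\begin{proof}
Since there are finitely many strata, there is a representation $V$ of $G$ which contains every admissible representation of every $G_x$. Choose $r$ with $V\otimes\cO\in\cD:=\langle\cD_{-r},\dots,\cD_0\rangle$.

Let $F\in\WW_\delta$ and $F'\in\cD_{-i}$ with $i>r$. Over the henselization of $X$ at a closed point, $F$ is a bounded complex of direct summands of sums of copies of $V\otimes\cO$ (\S\ref{local structure}). Since $p_*R\mathcal{H}om(V\otimes\cO,F')=0$, we get $p_*R\mathcal{H}om(F,F')=0$. Hence $\WW_\delta\subset\cD$, and $\WW_\delta$ is a retract of $\cD$ by Theorem \ref{window SOD}. Finally, the projections to the $\cD_{-i}$ and the sum of the inclusions show that $\cD$ is dominated by $\prod_{i\leq r}\cD_{-i}$.
\end{proof}

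\section{Decomposition theorem for algebras of finite global dimension}

In this section $\Lambda$ is a coherent sheaf of $\cO_X$-algebras of finite global dimension, so that $\Perf(\Lambda)=D^b(\operatorname{coh}\Lambda)$. Recall that finite global dimension is preserved by smooth base change. We start with a decomposition of the diagonal, in the spirit of Bloch and Srinivas \cite{BS}.

\begin{theorem}\label{geometric}
The category $\Perf(\Lambda)$ is dominated by $\Perf(Y)$ for a smooth, possibly disconnected, scheme $Y$ with a projective map to $X$.
\end{theorem}

\begin{proof}
Put $\Gamma=\Lambda\otimes_{\cO_X}\Lambda^{\mathrm{op}}$. Call a module $B$ over $\Lambda\otimes^L_{\cO_X}\Lambda^{\mathrm{op}}$ with bounded coherent cohomology a \emph{kernel}. The Grothendieck group of kernels is the Grothendieck group $G_0(\Gamma)$ of coherent $\Gamma$-modules. As $\Lambda$ has finite global dimension, $B\otimes^L_\Lambda-$ is an $X$-linear endofunctor of $\Perf(\Lambda)$. We obtain a homomorphism
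\[
G_0(\Gamma)\to K_0(\Fun_X(\Perf\Lambda,\Perf\Lambda)),\qquad[\Lambda]\mapsto[\mathrm{id}].
\]

Let $\pi:Y\to X$ be projective with $Y$ smooth. Let $P$ be a coherent left and $P'$ a coherent right $\pi^*\Lambda$-module. They define functors
\begin{align*}
a&:\Perf(\Lambda)\to\Perf(Y), & a(F)&=P'\otimes^L_{\pi^{-1}\Lambda}\pi^{-1}F,\\
b&:\Perf(Y)\to\Perf(\Lambda), & b(F)&=R\pi_*(P\otimes^L_{\cO_Y}F).
\end{align*}
By the projection formula $ba$ is given by the kernel $R\pi_*(P\otimes^L_{\cO_Y}P')$. Call such kernels \emph{elementary}.

We claim that elementary kernels span $G_0(\Gamma)_\QQ$. We show by induction on $d$ that their span contains the class of every $\Gamma$-module with support of dimension $\leq d$. Modulo modules with smaller support, these modules form the direct sum of the categories of finite length $\Gamma_\eta$-modules, where $\eta$ runs over the generic points of the $d$-dimensional subvarieties $Z\subset X$. Fix such a $Z$, put $k=\CC(Z)$, and let $\Sigma$ be a simple $\Gamma\otimes k$-module. It suffices to find elementary kernels supported on $Z$ such that the classes of their stalks at $\eta$ add up to a positive multiple of $[\Sigma]$.

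Choose a finite extension $k'/k$ such that $\Lambda\otimes k'$ modulo its radical is a product of matrix algebras over $k'$. Then every composition factor of $\Sigma\otimes_kk'$ has the form $\bar P\otimes_{k'}\bar P'$, for simple left and right $\Lambda\otimes k'$-modules $\bar P$ and $\bar P'$. By resolution of singularities there is a projective map $\pi:Y\to Z$ with $Y$ smooth and $\CC(Y)=k'$. Extend $\bar P$ and $\bar P'$ to coherent $\pi^*\Lambda$-modules. The resulting elementary kernel is supported on $Z$, and its stalk at $\eta$ is $\bar P\otimes_{k'}\bar P'$. Summing over all composition factors gives $[k':k][\Sigma]$. This proves the claim.

Thus $m[\Lambda]$ is a signed sum of elementary classes for some $m\geq1$. We absorb the signs by shifting the functors $a$, and take the disjoint union of the varieties $Y$.
\end{proof}

Let $\cC$ be an $X$-linear category and let $Z\subset X$ be an irreducible closed subvariety. Let $A$ be the strict henselization at a geometric generic point $\bar\eta$ of $Z$, and let $\fm$ be its closed point. Define the Galois module
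\[
L_Z(\cC):=\im\bigl(K_0(\cC_A^{\fm})_\QQ\to K_0(\cC_A)_\QQ\bigr).
\]
For $\cC=\Perf(\Lambda)$ this is the module $L_Z$ of the introduction. Our main result is the following.

\begin{theorem}\label{decomposition}
Let $\cC$ be dominated by $\Perf(\Lambda)$. Then the modules $L_Z(\cC)$ are finite dimensional, almost all of them vanish, and
\[
\cK(\cC)\simeq\bigoplus_Z\IC(Z,L_Z(\cC))^{\per}.
\]
Consequently $\Kt_\epsilon(\cC)_\QQ\simeq\bigoplus_Z\IH^\epsilon(Z,L_Z(\cC))$, and $HP_\epsilon(\cC)$ is the complexification of this space.
\end{theorem}

\begin{proof}
By Theorem \ref{geometric} and (K3), $\cK(\cC)$ is a direct summand of $(R\pi_*\QQ)^{\per}$ for a projective map $\pi$ with smooth source. By \cite{BBDG} the latter is a finite direct sum of objects $P^{\per}$ and $P^{\per}[1]$, where $P$ is a simple perverse sheaf. The endomorphism ring of $P^{\per}$ over $\QQ[\beta^{\pm1}]$ is $\bigoplus_{n\geq0}\Ext^{2n}(P,P)$. This is a finite dimensional graded algebra with a division algebra in degree $0$, so it is local. The Krull--Schmidt theorem now gives a finite decomposition
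\begin{equation}\label{KS}
\cK(\cC)\simeq\bigoplus_Z\bigl(\IC(Z,L^0_Z)\oplus\IC(Z,L^1_Z)[-1]\bigr)^{\per}
\end{equation}
for some generically defined local systems $L_Z^\epsilon$. We must show that $L^1_Z=0$ and $L_Z^0=L_Z(\cC)$ for every $Z$.

We read off these local systems from the intersection forms, as in \cite{dCM}. Fix $i:Z\to X$. Shrink $X$ around the generic point of $Z$, so that $Z$ is smooth, all remaining supports in \eqref{KS} contain $Z$, and $i^*$ and $i^!$ of each summand have locally constant cohomology sheaves.

Let $Z'$ be a support in which $Z$ has codimension $c>0$. For every local system $L$ occurring on $Z'$ we have
\[
\cH^ki^*\IC(Z',L)=0\quad(k\geq c),\qquad \cH^ki^!\IC(Z',L)=0\quad(k\leq c).
\]
So on these summands the natural map $i^!\to i^*$ is zero on cohomology sheaves. On the summands with support $Z$ it is the identity. Using Lemma \ref{base change} we find
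\[
L_Z^\epsilon\simeq\im\bigl(\cH^\epsilon i^!\cK(\cC)\to\cH^\epsilon i^*\cK(\cC)\bigr)
=\im\bigl(\cH^\epsilon\cK(\cC^Z)\to\cH^\epsilon\cK(\cC_Z)\bigr).
\]
The last map is induced by the functors $\cC^Z\to\cC\to\cC_Z$. By Lemma \ref{generic stalk} below its image is zero for $\epsilon=1$ and is $L_Z(\cC)$ for $\epsilon=0$. The statements about $\Kt$ and $HP$ follow from Lemma \ref{base change}.
\end{proof}

\begin{lemma}\label{generic stalk}
Let $\cC$ be dominated by $\Perf(\Lambda)$. On a dense open subset of $Z$ the sheaves $\cH^1\cK(\cC^Z)$ and $\cH^1\cK(\cC_Z)$ vanish, while $\cH^0\cK(\cC^Z)$ and $\cH^0\cK(\cC_Z)$ are local systems of finite rank with finite monodromy. The Chern character identifies the corresponding Galois modules with $K_0(\cC_A^{\fm})_\QQ$ and $K_0(\cC_A)_\QQ$ respectively.
\end{lemma}

\begin{proof}
The Galois module of a local system with finite monodromy is the colimit of its sections over the \'etale neighbourhoods of $\bar\eta$. The maps in the statement are the colimits of the Chern characters in (K2). All assertions pass to retracts, so we may take $\cC=\Perf(\Lambda)$.

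We may also replace $X$ by an affine \'etale neighbourhood of $\bar\eta$. So we may assume that $Z$ is smooth and that there is a surjection
\[
\Lambda\otimes\cO_Z\to\bar\Lambda=\prod_{j=1}^r\operatorname{Mat}_{n_j}(\cO_Z)
\]
with nilpotent kernel. Restriction and extension of scalars give functors
\[
\Perf(\bar\Lambda)\to\cC^Z,\qquad \cC_Z=\Perf(\Lambda\otimes^L_{\cO_X}\cO_Z)\to\Perf(\bar\Lambda).
\]
For a smooth affine $X$-scheme $T$ the algebras $\Lambda_T$ and $\bar\Lambda_T$ have finite global dimension. So after base change to $T$ the first functor induces an equivalence on $KH$ by Quillen's d\'evissage. The second does so by (K5). By (K2), (K3) and Morita invariance,
\[
\cK(\cC^Z)\simeq(\QQ_Z^{\per})^r,\qquad\cK(\cC_Z)\simeq(\QQ_Z^{\per})^r.
\]
The group $K_0(\cC_A^{\fm})$ has as a basis the $r$ simple $\Lambda_A$-modules. As $A$ is henselian, $K_0(\cC_A)$ has as a basis their projective covers. The Chern character sends each of these bases to the standard basis of $\QQ^r$.
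\end{proof}

\begin{corollary}\label{IH summand}
Let $X$ be irreducible and let $\Lambda$ have support $X$. Then $\IC(X,\QQ)^{\per}$ is a direct summand of $\cK(\Perf\Lambda)$. For every closed point $x$ the stalk $\IC(X,\QQ)_x$ has cohomology only in even degrees, of total dimension at most the number of simple $\Lambda$-modules supported at $x$.
\end{corollary}

\begin{proof}
The Galois module $L_X$ is the permutation module on the simple modules of $\Lambda\otimes\overline{\CC(X)}$. It is nonzero, so it contains the trivial module. For the second assertion apply Lemma \ref{generic stalk} to $Z=\{x\}$.
\end{proof}

\section{Relation between equivariant K-theory and intersection cohomology}

We return to the notation of \S\ref{sect GIT} and extend scalars to $\CC$. Let $J_x\subset\Rep(G_x)_\CC$ be the span of the classes $[F|_0]$, where $F$ is a perfect complex on $[N_x/G_x]$ supported on the null cone. The spaces $J_x$, $x\in S$, form a local subsystem $\cJ_S\subset\cR_S$. It is a direct sum of local systems of finite rank, and we define $\IC$ and $\IH$ summand by summand.

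\begin{theorem}\label{integrality}
We have
\[
\cK(\Perf\cX)_\CC\simeq\bigoplus_S\IC(\bar S,\cJ_S)^{\per},\qquad
\Kt_\epsilon(\cX)_\CC\simeq\bigoplus_S\IH^\epsilon(\bar S,\cJ_S).
\]
\end{theorem}

\begin{proof}
The functors $\cK$, $\Kt$ and $L_Z$ take the decomposition of Theorem \ref{SOD} to a direct sum, and Theorem \ref{decomposition} applies to each term. It remains to compute $L_Z(\Perf\cX)$.

Let $S$ be the stratum containing the generic point of $Z$, and let $U$ be a chart at a point $x\in Z\cap S$. By \eqref{local K0}, $K_0(\cX_A)_\CC$ is the Galois module of $\cR_S|_{Z\cap S}$. An object of $\Perf(\cX_A)^{\fm}$ comes from a perfect complex $F$ on $\cX_{U'}$ supported over $Z$, for some \'etale map $U'\to U$. Its class is the flat section $u\mapsto[F|_u]$ of $\cR_S$.

If $Z\neq\bar S$, this section vanishes on a dense open set, so it is zero. Hence $L_Z=0$.

Let $Z=\bar S$, and let $u\in U'$ be a closed point over $S$. The fibre of $U'\to\CC^s$ through $u$ is an \'etale neighbourhood of $0\in N_x\quot G_x$. Near $u$ the restriction of $F$ to this fibre is supported over $u$. It therefore descends to a complex on $[N_x/G_x]$ supported on the null cone, and $[F|_u]\in J_x$. Conversely, every such complex pulls back to a complex on $\cX_U$ supported over $S$. Hence $L_Z\otimes\CC=\cJ_S$.
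\end{proof}

\subsection{Case of a symmetric stack}
Assume that $\cX$ is symmetric. Put $E_x(h)=\det(1-h\mid N_x)$. Let $D_x$ be the Weyl discriminant of $G_x$. On each connected component, $D_x(h)$ is the lowest coefficient of the polynomial $\det(u+1-h\mid\mathfrak g_x)$ in $u$ which does not vanish identically. For general $h$ it is the denominator in \eqref{theta}.

Choose $k\geq1$ such that $k\delta$ is a line bundle. The fibre $L_{x,\delta}$ of $\cL_{S,\delta}$ then consists of the $\xi\in\Rep(G_x)_\CC$ such that
\begin{equation}\label{L def}
\xi^{2k}D_x^k=c\,h^{2k\delta}E_x^k\quad\text{for a locally constant function $c$ on $G_x$.}
\end{equation}
On each component of $G_x$ the solutions form a vector space of dimension at most one.

\begin{theorem}\label{window theorem}
Let $\cX$ be symmetric.
\begin{enumerate}
\item A class function $\xi$ lies in $J_x$ if and only if $E_x$ divides $\xi^2D_x$ in $\CC[G_x]$.
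\item $J_x\cap W_x=L_{x,\delta}$.
\item $\cK(\WW_\delta)_\CC\simeq\bigoplus_S\IC(\bar S,\cL_{S,\delta})^{\per}$, and
\[
\Kt_\epsilon(\WW_\delta)_\CC\simeq HP_\epsilon(\WW_\delta)\simeq\bigoplus_S\IH^\epsilon(\bar S,\cL_{S,\delta}).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Write $H,N,E,D,J,W$ for $G_x,N_x,E_x,D_x,J_x,W_x$. Fix a maximal torus and a Borel subgroup $T\subset B$ of $H^\circ$, the roots of $B$ being positive.

Let $C$ be a connected component of $H$. Choose $g\in C$ normalizing $T$ and $B$, and put $T_0=(T^g)^\circ$. We recall the following from \cite[\S\S7--8]{St} and \cite[\S1]{DiM}. Every element of $gT$ is semisimple and is $T$-conjugate to an element of $gT_0$. The $H^\circ$-conjugates of $gT_0$ are the semisimple elements of $C$, and they are dense. In particular $gT_0\to C\quot H^\circ$ is surjective. For $t\in gT_0$ the torus $T_0$ is maximal in the reductive group $Z_H(t)^\circ$, and for general $t$ the two are equal. We also use the fact that a rational function on a normal variety is regular if its pull-back under a surjective morphism of irreducible varieties is regular.

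Choose a strictly dominant cocharacter $\lambda$ of $T_0$ with $N^\lambda=N^{T_0}$. One can take a perturbation of the sum of the positive coroots. Let $N^+\subset N$ be the sum of the positive weight spaces of $\lambda$. It is stable under $B$ and $g$. Put
\[
\Delta(t)=\frac{\det\bigl(1-t\mid(N/N^+)^*\bigr)}{\det\bigl(1-t\mid(\mathfrak h/\mathfrak b)^*\bigr)}.
\]
Suppose that $E|_C\neq0$. Then $g$ has no nonzero fixed vector in $N^{T_0}$, so $N^{T_0}$ contributes nonzero constants to $E$ and $\Delta$ on $gT_0$. Since $N$ and $\mathfrak h$ are self-dual, we get
\begin{equation}\label{square}
E/D=(\text{unit})\cdot\Delta^2\quad\text{on }gT_0.
\end{equation}
By normality of $C\quot H^\circ$ and of $gT_0$, it follows that $E$ divides $\xi^2D$ if and only if the following holds for every $C$:
\begin{equation}\label{condition}
\xi|_C=0\ \text{ if }E|_C=0,\qquad \xi/\Delta\text{ is regular on }gT_0\ \text{ if }E|_C\neq0.
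\end{equation}
So (1) follows from Lemmas \ref{vanishing} and \ref{induction} below.

We turn to (2). Let $\phi$ be a nonzero regular function on $gT_0$ and let $\mu$ be a cocharacter of $T_0$. Define $\deg_\mu\phi$ to be the maximum of $\langle\mu,w\rangle$ over the monomials $z^w$ of the Laurent polynomial $\phi(gz)$. It is additive on products. Expanding the determinants we find $\deg_\mu E-\deg_\mu D=n(\mu)$ whenever $E|_C\neq0$.

Let $\xi\in J$ and $\xi|_C\neq0$. By (1) we have $E|_C\neq0$, and $q=\xi^2D/E$ is regular on $C$. Then
\[
\deg_\mu q=2\deg_\mu\xi-n(\mu).
\]
By Lemma \ref{Newton} below, $\xi\in W$ if and only if $\deg_\mu q\leq2\langle\mu,\delta\rangle$ for all such $C$ and all $\mu$. Applying this to $\mu$ and $-\mu$, we see that it means that $q(gz)$ is a multiple of the monomial $z^{2\delta}$. This is \eqref{L def} on $gT_0$, hence on $C$. Thus $J\cap W=J\cap L_{x,\delta}$. On the other hand \eqref{L def} forces $\xi$ to vanish on the components where $E$ does, and makes $q^k$, hence $q$, regular on the others. So $L_{x,\delta}\subset J$ by (1). This proves (2).

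For (3), Theorem \ref{decomposition} applies to $\WW_\delta$ by Lemma \ref{window dominated}. By Theorem \ref{window SOD}, $\WW_\delta$ is an $X$-linear retract of $\Perf(\cX)$. Therefore
\[
L_Z(\WW_\delta)=L_Z(\Perf\cX)\cap K_0((\WW_\delta)_A)_\QQ .
\]
By the same theorem and \S\ref{windows}, the identification \eqref{local K0} takes $K_0((\WW_\delta)_A)_\CC$ to $W_x$. Now use (2) and the computation of $L_Z(\Perf\cX)$ in the proof of Theorem \ref{integrality}.
\end{proof}

\begin{lemma}\label{vanishing}
Every $\xi\in J$ satisfies \eqref{condition}.
\end{lemma}

\begin{proof}
Let $\xi=[F|_0]$ with $F$ supported on the null cone $\mathcal N\subset N$. Let $t\in gT_0$, and let $c(t)$ be the codimension of $\mathcal N\cap N^t$ in $N^t$. We claim that $\xi|_{gT_0}$ vanishes at $t$ to order at least $c(t)$.

Indeed, $F|_{N^t}$ is the direct sum of the eigencomplexes $F_\zeta$ of $t$. These are $T_0$-equivariant, and
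\[
\xi(tz)=\sum_\zeta\zeta\,\tr(z,F_\zeta|_0),\qquad z\in T_0.
\]
The Taylor series of $\tr(z,F_\zeta|_0)$ at $z=1$ is the Chern character of $F_\zeta$ in $\prod_jH^{2j}_{T_0}(N^t)=\CC[[\operatorname{Lie}T_0]]$. It lifts to cohomology with supports in $\mathcal N\cap N^t$, which vanishes in degrees below $2c(t)$. This proves the claim.

Put $H'=Z_H(t)^\circ$. The map $N^t\quot H'\to N\quot H$ is finite \cite{Lu2}, so $\mathcal N\cap N^t$ is the null cone of the $H'$-module $N^t$.

Suppose that $E|_C=0$ and that $t$ is general. Then $N^t\neq0$, and $H'=T_0$ acts trivially on $N^t$. So $c(t)\geq1$ and $\xi(t)=0$. Hence $\xi|_C=0$.

Suppose that $E|_C\neq0$. For every $t\in gT_0$ the $T_0$-module $N^t$ is self-dual and has no zero weight. By the Hilbert--Mumford criterion the null cone of $N^t$ is a finite union of sets $H'\cdot(N^t)^{\mu>0}$, with $\mu$ a cocharacter of $T_0$. Each subspace $(N^t)^{\mu>0}$ has dimension at most $\frac12\dim N^t$ and is stable under a Borel subgroup of $H'$. Hence
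\[
c(t)\geq\tfrac12\dim N^t-\tfrac12\dim H'/T_0.
\]
On $gT_0$, the numerator and the denominator of $\Delta$ are products of nonzero constants and of factors $1-\alpha$, where $\alpha$ is a nonconstant character. Each such factor has a smooth reduced zero divisor. Exactly $\frac12\dim N^t$ factors of the numerator and $\frac12\dim H'/T_0$ factors of the denominator vanish at $t$. Taking for $t$ a general point of an arbitrary prime divisor, we see that $\xi/\Delta$ has no poles.
\end{proof}

The converse uses the shuffle formula for K-theoretical Hall induction (cf.\ \cite[\S3.1]{LSV}), here for a disconnected group.

\begin{lemma}\label{induction}
Every class function $\xi$ satisfying \eqref{condition} lies in $J$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is supported on the conjugates of one component $C$, and that $E|_C\neq0$. Let $\tilde T\subset\tilde B$ be the groups obtained from $T\subset B$ by adjoining $g$.

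The rational function $\sigma=\xi/\Delta$ on $gT$ is invariant under conjugation by $T$ and is regular on $gT_0$. So it is regular on $gT$. It is also invariant under $\tilde T$, because $\tilde T$ is generated by $T$ and any one element of $gT$. Extended by zero, $\sigma$ is an element of $\Rep(\tilde T)_\CC=\Rep(\tilde B)_\CC$.

The map $H\times^{\tilde B}N^+\to N$ is proper, and its image lies in the null cone. The direct image of $\sigma$ therefore gives an element $\xi'\in J$. By the Koszul resolution,
\[
\xi'=\sum_{j,l}(-1)^{j+l}\bigl[H^j\bigl(H/\tilde B,\sigma\otimes\wedge^l(N/N^+)^*\bigr)\bigr].
\]
Let $h$ be a general element of some component of $H$. It is semisimple and $Z_H(h)^\circ$ is a torus, so its fixed points on $H/\tilde B$ are isolated and reduced. The Atiyah--Bott formula gives
\[
\xi'(h)=\sum_{y\tilde B\,:\,y^{-1}hy\in\tilde B}(\sigma\Delta)(h_y),
\]
where $h_y$ is the image of $y^{-1}hy$ in $\tilde T$. Being semisimple, $y^{-1}hy$ is conjugate to $h_y$. So a term of the sum equals $\xi(h)$ if $h_y\in gT$, and it is zero otherwise. For general $h\in C$ the number of terms of the first kind is a positive constant. If $h$ is not conjugate into $C$ there are none. Hence $\xi'$ is a nonzero multiple of $\xi$.
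\end{proof}

\begin{lemma}\label{Newton}
A class function $\xi$ lies in $W$ if and only if
\[
\deg_\mu\xi\leq\langle\mu,\delta\rangle+\tfrac12n(\mu)
\]
for every component $C$ with $\xi|_C\neq0$ and every cocharacter $\mu$ of $T_0$.
\end{lemma}

\begin{proof}
The elements of $W$ satisfy these bounds by definition. For the converse we subtract from $\xi$ its part in $W$, and so assume that $\xi$ is a combination of inadmissible irreducible characters. Suppose that $\xi|_C\neq0$ for some $C$.

In a representation of $H$, only those $H^\circ$-isotypic components whose highest weight $w$ is fixed by $g$ contribute to traces on $C$. Each contributes a multiple of the twisted character $\tau_w$ of the irreducible $H^\circ$-module with highest weight $w$. We normalize it so that $\tau_w(gz)$ is $z^w$ plus terms coming from lower weights. Thus $\xi|_C=\sum c_w\tau_w$.

The $H^\circ$-constituents of an irreducible representation of $H$ are conjugate, so in an inadmissible representation each of them violates \eqref{window}. Hence, for a fixed $w$ with $c_w\neq0$, there is a dominant cocharacter $\mu$ of $T$ with
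\begin{equation}\label{violation}
\langle\mu,w\rangle>\langle\mu,\delta\rangle+\tfrac12n(\mu).
\end{equation}
On the dominant cone the contribution of the roots to $n$ is linear, so $n$ is convex there. Moreover $n$, $w$ and $\delta$ are $g$-invariant. So \eqref{violation} persists when we average $\mu$ over the powers of $g$, and we may take $\mu$ to be a cocharacter of $T_0$.

A $g$-invariant weight is determined by its restriction to $T_0$. After perturbing and rescaling $\mu$, we may therefore assume that it is strictly dominant and takes distinct values on the $w'$ with $c_{w'}\neq0$. The largest of these values is then $\deg_\mu\xi$. So $\deg_\mu\xi\geq\langle\mu,w\rangle$, and \eqref{violation} contradicts the assumed bound.
\end{proof}

\section{Categories of matrix factorizations and their K-theory}

Let $f$ be a regular function on $X$, let $i:X_0\to X$ be its zero locus, and let $\Kos$ be its Koszul dg algebra. For an $X$-linear category $\cC$ let $\cC_0^b$ be the category of $\Kos$-modules in $\cC$. Let $\cC_0\subset\cC_0^b$ be the thick subcategory generated by the free modules $\Kos\otimes F$. We define $\MF(\cC,f)$ as the idempotent completion of $\cC_0^b/\cC_0$.

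For a smooth scheme or stack this is the singularity category of the derived zero locus, i.e.\ the usual category of matrix factorizations. For $\cC=\WW_\delta$ it is the quasi-BPS category.

Let $\psi_f$ denote the nearby cycles and let $\varphi_f$ be the fibre of $i^*\to\psi_f$. We write $(-)^{\inv}$ for the fibre of $1-\text{(monodromy)}$. The next result extends the main theorem of \cite{BRTV}, in its Betti form, and is proved by the same method.

\begin{proposition}\label{MF}
Let $\cC$ be dominated by $\Perf(\Lambda)$, where $\Lambda$ has finite global dimension. Then $\cK(\MF(\cC,f))\simeq i_*\varphi_f^{\inv}\cK(\cC)$, and $\Kt(\MF(\cC,f))_\QQ$ is the hypercohomology of this complex.
\end{proposition}

\begin{proof}
The natural functors $\cC_0^b\to\cC^{X_0}$ and $\cC_0\to\cC_{X_0}$ induce isomorphisms on $\cK$ and on $\Kt_\QQ$, and the map in (K4) is invertible for their targets. Indeed, by Theorem \ref{geometric} it suffices to check this for $\cC=\Perf(Y)$ with $Y$ smooth. Then $\cC_0^b$ is the bounded coherent derived category of the derived zero locus, and its formation commutes with smooth base change. So the assertions follow from d\'evissage, (K5), (K1) and (K4). In particular $\Kt(\MF(\cC,f))_\QQ$ is the hypercohomology of $\cK(\MF(\cC,f))$.

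By (K1) and Lemma \ref{base change}, $\cK(\MF(\cC,f))$ is the cone of a map
\[
\theta:i_*i^*\cK(\cC)\to i_*i^!\cK(\cC).
\]
By adjunction $\theta$ is determined by its composition with $\cK(\cC)\to i_*i^*\cK(\cC)$. This composition is induced by $\Kos\otimes-:\cC\to\cC^{X_0}$. As $\cK$ is lax monoidal, it is the product with the class of $\Kos$ in $H^0_{X_0}(X,\QQ^{\per})$. That class is the pull-back under $f$ of the generator of $H^2_{\{0\}}(\CC,\QQ)$.

It remains to recall that for a constructible complex $F$ the cone of this product $i^*F[-2]\to i^!F$ is $\varphi_f^{\inv}F$. Let $j$ be the inclusion of $X\setminus X_0$. Then $\varphi_f^{\inv}F$ is the fibre of
\[
(i^*F)^{\inv}=i^*F\oplus i^*F[-1]\to\psi_f^{\inv}F=i^*Rj_*j^*F.
\]
The first component of this map is the restriction, whose fibre is $i^!F$. The second is the product with the pull-back of the generator of $H^1(\CC^*,\QQ)$, whose boundary generates $H^2_{\{0\}}(\CC,\QQ)$. The claim follows.
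\end{proof}

\begin{corollary}\label{quasi-BPS}
Let $\cX$ be symmetric. Then
\[
\cK(\MF(\WW_\delta,f))_\CC\simeq\bigoplus_S\bigl(i_*\varphi_f^{\inv}\IC(\bar S,\cL_{S,\delta})\bigr)^{\per},
\]
and $\Kt(\MF(\WW_\delta,f))_\CC$ is the hypercohomology of this complex.
\end{corollary}

\begin{proof}
Combine Lemma \ref{window dominated}, Theorem \ref{window theorem} and Proposition \ref{MF}.
\end{proof}

We now relate these summands to BPS sheaves. For a smooth symmetric stack which is generically a gerbe over its good moduli space, with stabilizers whose identity component is a torus, the BPS sheaf of a function $f$ is, up to a shift, $\varphi_f$ of the intersection complex of the moduli space \cite{DM,BDIKP}.

Let $x\in S$, and let $y\in M$ be the chosen point with stabilizer $G_x$. Pick a general element $t$ in each component of $G_x$ on which $E_x\neq0$. Let $X^t$ be the connected component of $M^t\quot Z_G(t)$ containing the image of $y$, and let $\nu_t:X^t\to X$ be the natural map.

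\begin{proposition}\label{sectors}
The complex $\varphi_f\IC(\bar S,\cL_{S,\delta})$ is a direct summand, compatibly with monodromy, of the sum of BPS sheaves $\bigoplus_t\nu_{t*}\varphi_{f\nu_t}\IC(X^t,\CC)$.
\end{proposition}

\begin{proof}
By \cite{Lu2} the map $\nu_t$ is finite, and a point of $M^t$ has closed $Z_G(t)$-orbit exactly when it has closed $G$-orbit. Since $N_x^t=0$, the slice of $[M^t/Z_G(t)]$ at $y$ is the trivial representation $\CC^s$ of $Z_{G_x}(t)$, and the identity component of this group is a torus. So over $X^t$ the stack is of the kind just described, and $\nu_t(X^t)=\bar S$.

Evaluation of class functions at the elements $t$ defines a map of local systems $\cL_{S,\delta}\to\bigoplus_t\nu_{t*}\CC$ on a dense open subset of $S$. It is injective because $\Theta_\delta(t)\neq0$, and it splits because the monodromy is finite. Now take intersection complexes and vanishing cycles. Both commute with finite direct images.
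\end{proof}

\section{Example: Symmetric quivers and symmetric matrices}

\subsection{}\label{count}
Let $M$ be a self-dual representation of $G$. By Lemma \ref{generic stalk}, the stalk of $\cK(\WW_\delta)_\CC$ at the origin is $W_0$ in even degrees and zero in odd degrees. The strata are cones, so the stalks of the complexes $\IC(\bar S,\cL_{S,\delta})$ at the origin agree with their hypercohomology. Theorem \ref{window theorem} gives
\begin{equation}\label{lattice points}
\#\{\text{admissible representations of }G\}=\sum_S\dim\IH^*(\bar S,\cL_{S,\delta}).
\end{equation}
For connected $G$ the left hand side is the number of dominant weights in a polytope.

\subsection{}
Let $\cX$ be the stack of representations of dimension vector $\gamma$ of a symmetric quiver $Q$ with Euler form $\chi_Q$. Then $\Kt_0(\cX)$ is the degree $\gamma$ part of the K-theoretical Hall algebra of \cite{LSV}. A point $x$ is a semisimple representation $\bigoplus_jV_j^{m_j}$, where the $V_j$ are distinct simple representations of dimension vectors $\gamma_j$. We have $G_x=\prod_j\GL(m_j)$ and, up to a trivial summand,
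\[
N_x=\bigoplus_{j,l}\Ext^1(V_j,V_l)\otimes\Hom(\CC^{m_j},\CC^{m_l}).
\]

Suppose that some $m_j>1$. If $\Ext^1(V_j,V_j)\neq0$ then $E_x=0$, and otherwise $\Theta_\delta$ has a pole. In both cases $L_{x,\delta}=0$.

If all $m_j=1$ then, up to a constant,
\[
\Theta_\delta=\prod_jz_j^{\delta(\gamma_j)}\prod_{j<l}\bigl((z_j/z_l)^{1/2}-(z_l/z_j)^{1/2}\bigr)^{-\chi_Q(\gamma_j,\gamma_l)},
\]
where $\delta(\gamma_j)$ is the weight of $\delta$ under the scaling of $V_j$. This is single valued exactly when
\[
\delta(\gamma_j)+\tfrac12\chi_Q(\gamma_j,\gamma-\gamma_j)\in\ZZ\quad\text{for all }j.
\]
Exchanging two summands with the same dimension vector $\gamma_j$ multiplies $\Theta_\delta$ by $(-1)^{\chi_Q(\gamma_j,\gamma_j)}$. So $\Kt(\WW_\delta)_\CC$ is a sum, over these partitions of $\gamma$, of supersymmetric products of the intersection cohomology of quiver moduli. This recovers the formula of \cite{PT}.

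\subsection{}\label{matrices}
Let $G=\mathrm{SO}(3)$ act on $r$-tuples of traceless symmetric $3\times3$ matrices, where $r\geq2$, and let $\delta=0$. For a primitive cocharacter we have $n(\mu)=3r-1$. So there are $\lfloor(3r+1)/2\rfloor$ admissible representations.

The stabilizers $G_x$ are $1$, $\ZZ/2\ZZ$, $(\ZZ/2\ZZ)^2$, $\mathrm O(2)$ and $\mathrm{SO}(3)$. The function $E_x$ vanishes on $(\ZZ/2\ZZ)^2$, on $\mathrm{SO}(3)$, and on the non-identity component of $\mathrm O(2)$. On the identity component of $\mathrm O(2)$ we have, up to a constant,
\[
\Theta_0=(z-z^{-1})^r(z^{1/2}-z^{-1/2})^{r-1}.
\]
This is either multivalued or odd under $z\mapsto z^{-1}$, so it is not a class function.

Two strata remain, each with the constant local system of rank one. They are the open stratum and the stratum $S$ with stabilizer $\ZZ/2\ZZ$, which consists of tuples with a common eigenvector. Hence
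\[
\left\lfloor\frac{3r+1}{2}\right\rfloor=\dim\IH^*(X)+\dim\IH^*(\bar S).
\]
The second term comes from the fixed locus of an involution, and $\bar S$ is not the image of the fixed locus of any cocharacter.

The normalization of $\bar S$ is $\CC^r\times\bigl((\CC^2)^r\quot\mathrm O(2)\bigr)$. Apply \eqref{lattice points} to $\mathrm O(2)$ acting on $(\CC^2)^r$. There are $2+\lfloor r/2\rfloor$ admissible representations. The stratum of a reflection contributes $1$, and the origin contributes $1$ if $r$ is even and $0$ otherwise. Thus $\dim\IH^*(\bar S)=\lceil r/2\rceil$, and therefore $\dim\IH^*(X)=r$.

\end{document}
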